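\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{THEOREM}
\newtheorem{lem}{LEMMA}
\theoremstyle{definition}
\newtheorem{rem}{REMARK}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\al}{\alpha}
\newcommand{\la}{\Lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\Lg}{\mathcal L}
\newcommand{\G}{\mathcal G}
\newcommand{\Rr}{\mathcal R}
\newcommand{\Zz}{\mathcal Z}
\newcommand{\Ss}{\mathcal S}
\newcommand{\Dd}{\mathcal D}
\newcommand{\Cv}{\mathsf C}
\newcommand{\Mm}{\mathsf M}
\newcommand{\Nn}{\mathsf N}
\newcommand{\hh}{\mathfrak h}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}

\begin{document}
\title[Self-energy of an electron with spin]
{The self-energy of an electron with spin for arbitrary coupling and cutoff}
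\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the ground state energy of a free electron with spin, coupled to
a photon field with ultraviolet cutoff $\la$. First, we show that it
differs from $2\al\pi^{-1}[\la-\ln(1+\la)]$ by at most
$C_\eta\al^2\la^{4/3+\eta}$, for all $\eta>0$, all $\la\ge1$ and all values
of the coupling constant $\al$.

Second, we show that the exponent $4/3$ is optimal: for every fixed $\al>0$
the self-energy equals $\la^{4/3+o(1)}$. The bounds of Lieb and Loss had
placed the exponent between $1$ and $3/2$.
\end{abstract}
\maketitle

\section{Introduction and main results}

Non-relativistic quantum electrodynamics with a fixed ultraviolet cutoff
$\la$ has a well developed mathematical theory, see e.g.\ \cite{BFS,GLL}.
Much less is known about the dependence on $\la$, even for the self-energy
of one free electron. This quantity has been approached from two sides.

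For small coupling $\al$, Hainzl \cite{H} found the first order term.
Catto and Hainzl \cite{CH} found the second, and Barbaroux and Vugalter
\cite{BV} reduced the remainder to $O(\al^3)$, both for fixed $\la$.
The regime of fixed $\al$ and large $\la$ was first studied by Lieb and Loss
\cite{LL}. For a particle without spin they conjectured the order
$\la^{12/7}$. This was proved for product states by Bach and Hach \cite{BH},
and recently in general by Futakuchi \cite{F}. With spin, the best bounds
known to us are those stated in \cite[Theorem 1.7]{LL}: an upper bound of
order $\sqrt\al\,\la^{3/2}$ and a lower bound linear in $\la$. We treat the
electron with spin in both regimes at once and determine the exponent.

The results are stated below, and Section 2 fixes the notation. Sections 3
and 4 contain the proofs. Five auxiliary lemmas are proved in the appendix.

\subsection{The first order term and its error}
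We use the model and the units of \cite{H}. On
$L^2(\R^3;\C^2)\otimes\mathcal F$, with $\mathcal F$ the photon Fock space, let
\begin{equation}
T=(p+\sqrt\al A(x))^2+\sqrt\al\,\sigma B(x)+H_f,\qquad
\Sigma_\al=\inf\operatorname{spec}T .
\end{equation}
Here $p=-i\nabla$, $\sigma$ denotes the Pauli matrices, $B=\curl A$, and
\begin{gather*}
A(x)=\sum_{\lambda=1,2}\int_{|k|\le\la}
\frac{\mathbf e_\lambda(k)}{2\pi|k|^{1/2}}
\big[a_\lambda(k)e^{ikx}+a^*_\lambda(k)e^{-ikx}\big]dk,\\
H_f=\sum_{\lambda=1,2}\int|k|\,a_\lambda^*(k)a_\lambda(k)\,dk,
\end{gather*}
with real orthonormal vectors $\mathbf e_\lambda(k)\perp k$. For
self-adjointness see \cite{Hi}. Theorem 1 of \cite{H} bounds the difference
between $\Sigma_\al$ and $2\al\pi^{-1}[\la-\ln(1+\la)]$ by
\begin{equation}\label{old}
C_1\al^2(\la^2+\la^3)+C_2\al^3(\la^3+\la^4)\ln(1+\la).
\end{equation}
We improve this as follows.

\begin{thm}\label{t1}
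Let $\eta>0$ and $N\ge2$. For all $\al>0$ and $\la\ge1$,
\begin{multline}
-C\al^2\la\ln^2(1+\la)\le\Sigma_\al-2\al\pi^{-1}[\la-\ln(1+\la)]\\
\le C_{N,\eta}\,\la^\eta\big(\al^2\la+\al^N\la^{4/3}\big),
\end{multline}
with constants independent of $\al$ and $\la$. In particular,
\begin{equation}\label{new}
\big|\Sigma_\al-2\al\pi^{-1}[\la-\ln(1+\la)]\big|
\le C_\eta\,\al^2\la^{4/3+\eta}.
\end{equation}
\end{thm}

Thus, as $\al\to0$, the first order term is the leading one throughout
$1\le\la\le\al^{-K}$, for any fixed $K$. The bound \eqref{old} gives this
only when $\al\la^2\to0$.

\subsection{The ultraviolet limit}
For fixed $\al$, however small, the first order term eventually ceases to
dominate, and the exponent in \eqref{new} cannot be lowered.

\begin{thm}\label{t2}
For every $\al>0$,
\begin{equation}
\lim_{\la\to\infty}\frac{\ln\Sigma_\al}{\ln\la}=\frac43 .
\end{equation}
\end{thm}

\begin{rem}
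We do not prove that $\la^{-4/3}\Sigma_\al$ converges, or even that it stays
between two positive constants.
\end{rem}

\begin{rem}
Our first trial state continues those of \cite{H,CH} to all orders. The
second lets the electron run along a magnetic flux tube; it uses the one-way
motion in the lowest Landau level familiar from \cite{NN}. Commutators with
the electric field were used for lower bounds in \cite{LL}, and the current
as the gradient of the energy with respect to $A$ is a tool of \cite{EH}.
The lower bound in Theorem \ref{t2} rests on rare field configurations, as
suggested by the physics of disordered Weyl operators \cite{NHS}.
\end{rem}

\section{Notation}

Put $g=\sqrt\al$ and $\ep=1/\la$. By scaling, $\Sigma_\al=\la^2E(\ep)$, where
\begin{equation}
E(\ep)=\inf_{\|\Psi\|=1}\big\{\|Q\Psi\|^2+\ep(\Psi,H_f\Psi)\big\},\qquad
Q=\sigma\Pi,\quad\Pi=p+gA,
\end{equation}
and \emph{from now on the cutoff in $A$ equals $1$}. Photons with $|k|>1$
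decouple and are omitted. Recall that $Q^2=\Pi^2+g\sigma B$.

We include the polarization in the variable $k$ and write
$G(k)=\mathbf e(k)/(2\pi|k|^{1/2})$ and $D=\int G(k)a(k)dk$. At total
momentum $P$ the operator $Q$ becomes
$Q(P)=\sigma(P-P_f+gD+gD^*)$ on $\C^2\otimes\mathcal F$, with $P_f$ the field
momentum. The first order term in Theorem \ref{t1} equals
$\la^2g^2E_1(\ep)$, where
\begin{equation}
E_1(\ep)=\int\frac{\ep|G(k)|^2}{|k|+\ep}\,dk
=\frac2\pi\int_0^1\frac{\ep t\,dt}{t+\ep}\le\ep .
\end{equation}

We also use the Schr\"odinger representation. A function is
\emph{band-limited} if its Fourier transform is supported in $|k|\le1$.
Let $\hh$ be the space of real, band-limited, divergence-free $L^2$ vector
fields. Functions of $k$ act as Fourier multipliers. Then $A$ is a smooth
stationary Gaussian field with covariance $\Cv=2\pi|k|^{-1}$ on $\hh$, and
\begin{equation}
(\Psi,H_f\Psi)=2\pi\|\nabla_A\Psi\|^2,
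\end{equation}
where $\nabla_A$ is the gradient in $\hh$. Powers of $\Cv$ are understood to
include the projection onto $\hh$. The Gaussian expectation is $\EE$. For
fixed $A$, the scalar product and norm of $L^2(\R^3;\C^2)$ are
$\langle\cdot,\cdot\rangle$ and $\|\cdot\|_x$. The current
$j=\Psi^\dagger\sigma\Psi$ satisfies, pointwise,
\begin{equation}\label{cur}
|j|=|\Psi|^2,\qquad|\nabla_xj|\le C|\Psi||\Pi\Psi| .
\end{equation}
A \emph{smooth state} is a finite sum of $C_c^\infty$ spinors times smooth
functions, with polynomially bounded derivatives, of finitely many variables
$\int f\cdot A$, $f\in\hh$. These states are a form core.

We often use the sampling theorem: for band-limited $F$ and $f$,
$\sum_{n\in\Z^3}f(x-n)F(n)=(f*F)(x)$ and $\sum_n|F(n)|^2=\|F\|_2^2$.

\section{Proof of Theorem \ref{t1}}

\subsection{Upper bound for small coupling}
Let $g\le1$, let $S(q)=\sigma q/(|q|^2+\ep|q|)$ with $S(0)=0$, and let
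$\psi_0$ be the vacuum with spin up. At $P=0$ we take
\[
\Psi=\sum_{n=0}^Ng^n\psi_n,\qquad\psi_n=S(P_f)\,\sigma A(0)\,\psi_{n-1}.
\]
Then $\|\Psi\|\ge1$ and
\[
Q(0)\Psi=\sum_{n=1}^Ng^n\frac{\ep}{|P_f|+\ep}\,\sigma A(0)\psi_{n-1}
+g^{N+1}\sigma A(0)\psi_N .
\]
We expand by Wick's theorem and apply Lemma \ref{graphs}. Since $S(0)=0$,
only irreducible pairings occur. The vacuum component of
$\sigma A(0)\psi_{n-1}$ is a sum of terms $\Gamma_\pi(0)\psi_0=0$. Hence the
$n$-th term above has norm $g^n\ep\|\psi_n\|$. Moreover, $\|\psi_n\|^2$ is a
sum of expectations of terms $\Gamma'_\pi(0)$, with $S^2$ on the marked line.
So $\|\psi_n\|^2\le C_{n,\eta}\ep^{-\eta}$.

The vector $\psi_n$ has at most $n$ photons, and their number has the parity
of $n$. Thus the energy contains no term of order $g^3$. Since
$\ep^2\|\psi_1\|^2+\ep(\psi_1,H_f\psi_1)=E_1(\ep)$, we get
\begin{equation}\label{up1}
E(\ep)\le g^2E_1(\ep)+C_{N,\eta}\,\ep^{-\eta}(g^4\ep+g^{2N}).
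\end{equation}

\subsection{Upper bound for large cutoff}
We show that for all $\al>0$ and $\la\ge1$
\begin{equation}\label{up2}
\Sigma_\al\le C_\eta(\al^{-1}+\al^2)\la^{4/3+\eta}.
\end{equation}
This gives the upper bound of Theorem \ref{t1}, with $2\eta$ for $\eta$, if
$\al\ge1$ or $\la^\eta\ge\al^{-N-1}$. In the remaining case we use
\eqref{up1} with $N+\lceil(N+1)/\eta\rceil$ in place of $N$.

Let $a$ be a real band-limited Schwartz vector field. We produce its
transverse part by a coherent shift of $gA$, and its longitudinal part by a
gauge transformation. This shows that, for any $\Psi$,
\begin{equation}\label{shift}
E(\ep)\|\Psi\|^2\le\|(Q+\sigma a)\Psi\|^2+2\ep(\Psi,H_f\Psi)
+C\ep g^{-2}\|a\|_2^2\|\Psi\|^2 .
\end{equation}
Fix an integer $N\ge1/\eta$ and put
\[
\varsigma=\la^\eta,\qquad L=\la^{1/3},\qquad\lambda=C_0(1+g)\varsigma,\qquad
x=(X/\lambda,z),\quad X\in\R^2,
\]
with $C_0$ large depending on $N$. Take $\Dd,\beta,b,u_0$ from Lemma
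\ref{twod}. The potential $a_0=\lambda(-X_2,X_1,\beta(|X|^2-b))$ satisfies
$\sigma(p+a_0)=\lambda\Dd+\sigma_3p_z$. Choose a real Schwartz function
$\vartheta$ with spectrum in $[-\frac12,\frac12]$ and
$\vartheta(t)=1+O(|t|^N)$, and set
$a=\vartheta(x_1)\vartheta(x_2)\vartheta(z/(\varsigma L))\,a_0$. This field is
band-limited, and
\begin{equation}\label{aa}
\|a\|_2^2\le C\lambda^6\varsigma L,\qquad
|a-a_0|\le C\lambda\varsigma^{-N}\langle X\rangle^{N+2}\quad(|z|\le L).
\end{equation}

Let $W=g\sigma A(X/\lambda,z)$. We solve
$(\lambda\Dd+\sigma_3(p_z+\theta)+W)u=0$ by formal series
$u=\sum\lambda^{-n}u_n(X,z)$ and $\theta=\sum\lambda^{-n}\theta_n(z)$, treating
$W$ as given. This means
\[
\Dd u_{n+1}=-(\sigma_3p_z+W)u_n-\sum_{i=0}^n\theta_i\sigma_3u_{n-i}.
\]
As $\langle u_0,\sigma_3u_0\rangle\ne0$ in $L^2(\R^2)$, exactly one $\theta_n$
makes the right side orthogonal to $u_0$. We apply the reduced resolvent of
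$\Dd$ and add a real multiple of $u_0$, chosen so that
$\langle u,\sigma_3u\rangle=\langle u_0,\sigma_3u_0\rangle$ as a formal series.
The imaginary part of the scalar product of the equation with $u$ is
$\Im\theta\,\langle u,\sigma_3u\rangle-\frac12\partial_z\langle u,\sigma_3u\rangle$.
Hence all $\theta_n$ are real.

Now truncate $u$ to $n\le N$ and $\theta$ to $n<N$. With a normalized
$f\in C_c^\infty(-1,1)$, our trial state is
\[
\Psi=\lambda L^{-1/2}f(z/L)\exp\Big(i\int_0^z\theta\Big)u(X,z).
\]
For a vector field $U$ let
$[U](z)=\max_{i\le N}\sup_{x_\perp}\langle x_\perp\rangle^{-1}
|\partial_z^iU(x_\perp,z)|$.
All moments of $[A](z)$ are finite and independent of $z$. The terms $u_n$
and $\theta_{n-1}$ are polynomials of degree at most $n$ in $W$ and its
$z$-derivatives. By Lemma \ref{twod} they are bounded by
$C(1+g)^n(1+[A])^n$, for $u_n$ in every polynomially weighted $L^2$ norm.
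Therefore $\frac12\le\|\Psi\|\le2$ if $C_0$ is large and, using \eqref{aa},
\[
\|(Q+\sigma a)\Psi\|\le C(L^{-1}+\lambda\varsigma^{-N}).
\]
Similarly, the derivatives of $u$ and $\theta$ in a direction $U\in\hh$ are
bounded by $C\lambda(1+[A])^N[U]$. Sobolev's inequality gives
$\int[U]^2dz\le C\|U\|_2^2$. So the phase contributes at most $C\lambda^2L$ to
$\|\nabla_A\Psi\|^2$. The factor $u$ contributes at most $C\lambda^2$. Indeed,
summing squares over an orthonormal basis of $\hh$ amounts to averaging over
the stationary Gaussian field $U$ with covariance $1$ on $\hh$, and
$\EE[U]^2\le C$ for this field. By \eqref{shift},
\[
E(\ep)\le C\big(L^{-2}+\lambda^2\varsigma^{-2N}+\ep\lambda^2L
+\ep g^{-2}\lambda^6\varsigma L\big)
\le C(\al^{-1}+\al^2)\la^{-2/3+7\eta},
\]
which proves \eqref{up2}.

\subsection{Lower bound}
With $l(t)=\ln(3/t)$ we have to show
\begin{equation}\label{low}
E(\ep)\ge g^2E_1(\ep)-Cg^4\ep\,l(\ep)^2 .
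\end{equation}
Since $E\ge0$ and $E_1\le\ep$, we may assume that $g$ is small, and we need
only consider normalized states with $(\Psi,H_f\Psi)\le g^2$.

We first prove \eqref{low} for $g^2\le\ep\le2$ and for the operator $Q'$ in
which the photons with $|k|<4g^2$ are decoupled. These photons may then be
omitted. Fix $P$, and let $\Psi=\{\psi_0,\psi_1,\dots\}$ and $Y=Q'(P)\Psi$.
Subscripts now denote photon numbers. The mean photon number $\bar n$ is at
most $1/4$. So $Y_0=\sigma P\psi_0+g\sigma D\psi_1$ and $D^*D\le CH_f$ give
\begin{equation}\label{P}
|P|\le C(\|Y_0\|+g^2).
\end{equation}
For fixed $k$ put $\chi=a(k)\Psi$, $y=a(k)Y$ and $l=l(|k|)$. The commutation
relations give
\begin{align*}
y_0&=\sigma(P-k)\chi_0+g\sigma D\chi_1+g\sigma G(k)\psi_0,\\
y_1&=\sigma(P-k-P_f)\chi_1+g\sigma(D^*\chi_0+D\chi_2)+g\sigma G(k)\psi_1 .
\end{align*}
Since $\sup_q\int|G(k')|^2(|q-k'|+|k|)^{-2}dk'\le Cl$, the second equation
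implies
\[
\|D\chi_1\|\le Cl^{1/2}\big(\|y_1\|+|k|\|\chi_1\|+g\|\chi\|+g|G|\|\psi_1\|\big).
\]
We insert this into the first. With $w^2=\|y_0\|^2+\frac12\|y_1\|^2$,
Schwarz' inequality yields
\begin{equation}\label{one}
g|G|\big(\|\psi_0\|-Cgl^{1/2}\|\psi_1\|\big)
\le(1+Cg^2l)w+(|k|+|P|+Cg^2l)\|\chi\| .
\end{equation}
The squared positive part of the left side is at least
$g^2|G|^2(1-2\bar n-Cg^2l)$. The energy of $\Psi$ is at least
\[
\|Y_0\|^2+2g^2\ep\bar n
+\int_{|k|\ge4g^2}\big[w^2+\ep(|k|-2g^2)\|\chi\|^2\big]dk .
\]
Put $b=|P|+g^2l$. By \eqref{one} and Schwarz' inequality, the integrand is at
least
\[
\frac{g^2\ep|G|^2}{|k|+\ep}
\Big(1-2\bar n-Cg^2l-C\,\frac{b+b^2/|k|}{|k|+\ep}\Big).
\]
The term with $\bar n$ is compensated by $2g^2\ep\bar n$. The missing region
$|k|<4g^2$ and the term with $g^2l$ cost $Cg^4\ep$. By \eqref{P}, the last
term costs at most
\[
Cg^2\ep\,l(\ep)\big(\|Y_0\|+g^2l(\ep)\big)+Cg^2\big(\|Y_0\|^2+g^4l(\ep)^2\big)
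\le\|Y_0\|^2+Cg^4\ep\,l(\ep)^2 .
\]
This proves \eqref{low} for $Q'$.

Now let $g^2\le\ep\le1$. For the states under consideration the usual
$H_f$-bounds give $\|(Q-Q')\Psi\|\le Cg^3$. Hence
\[
\|Q\Psi\|^2\ge\frac{\ep}{\ep+g^2}\|Q'\Psi\|^2-Cg^4\ep .
\]
We apply the result for $Q'$ at $\ep+g^2$. The derivative of $E_1(\ep)/\ep$ is
$O(l(\ep))$, so \eqref{low} follows. Finally, $E(\ep)/\ep$ is non-increasing.
For $\ep<g^2$ it is therefore at least
$E(g^2)/g^2\ge2\pi^{-1}g^2-Cg^4l(\ep)^2$, which again implies \eqref{low}.

\section{Proof of Theorem \ref{t2}}

The upper bound is \eqref{up2}. For the lower bound we fix $\al$ and allow
constants to depend on it. Suppose that $E(\ep)<\la^{-2/3-6\gamma}$ along a
sequence $\la\to\infty$, for some $0<\gamma<1/100$. By IMS localization and
translation invariance there is a normalized smooth state $\Psi$, vanishing
for $|x|>\la$, with
\begin{equation}\label{apri}
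\|Q\Psi\|\le C\la^{-3\gamma}/M,\qquad\|\nabla_A\Psi\|^2\le CM,\qquad
M=\la^{1/3}.
\end{equation}
Let $\Lg=\ln\la$. For large $\la$ we shall derive the contradiction
\[
c\Lg^{-6}\le\|\Pi\Psi\|^2\le C\Lg^{-7}.
\]
The field in the state $\Psi$ can be far from Gaussian only in a volume of
about $M$. Sections 4.2 and 4.3 show that such a volume carries almost no
current. The rest of space is treated by a local estimate, Lemma \ref{local}.

\subsection{Decomposition of the field}
Put $\kappa=\Lg^{-7}$, $\mu=\Lg^{-16}$ and $\Zz=\{n\in\Z^3:|n|\le3\la\}$. Let
$\ell$ be an odd integer nearest to $\Lg^{20}$. Let $0\le\zeta_\mu(k)\le1$ be
radial, equal to $1$ for $2\mu\le|k|\le1-2\mu$ and supported in
$\mu\le|k|\le1-\mu$. We build it by rescaling a fixed step function of Gevrey
class $2$, and write $\zeta=\zeta_\mu$. The kernels of $\zeta\Cv^{\pm1/2}$, and
their derivatives of any fixed order, are then bounded by
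$\Lg^Ce^{-c\sqrt{\mu|x|}}$. This is $O(\la^{-\infty})$ for $|x|\ge c\ell$.

Let $\phi$ be the kernel of $\zeta\Cv^{1/2}$. Comparing covariances, we can
enlarge the probability space so that
\begin{equation}
A(x)=\sum_{n\in\Z^3}\phi(x-n)\xi_n+A'(x).
\end{equation}
Here the $\xi_n\in\R^3$ are independent standard Gaussian vectors, and $A'$ is
independent of them, with covariance $(1-\zeta^2)\Cv$. The variables
$Z_n=\xi_n-(\zeta\Cv^{-1/2}A)(n)$ are independent of $A$.

\subsection{Large fields}
Let $\lambda_i(U)$ run through the components of
\[
\Lg^{-1}(\Cv^{-1/2}U)(n)\quad\text{and}\quad\kappa^{-1}((1-\zeta)U)(n),
\qquad n\in\Zz .
\]
Then $\sum_i\lambda_i(U)^2\le\Lg^C\|U\|_2^2$ on $\hh$, and each $\lambda_i(B)$
has variance $O(\Lg^{-2})$. Let $\mathfrak k\subset\hh$ be spanned by the
vectors representing the $\lambda_i$. Define $\beta\in\mathfrak k$ by
$\lambda_i(\beta)=\lambda_i(B)$, and put
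\[
\mathcal P=\{U\in\mathfrak k:\max_i|\lambda_i(U)|\le1\},\qquad
F=\dist(\beta,\mathcal P).
\]
The event $F\ne0$ has probability $O(\la^{-\infty})$, and
$\EE\|\beta\|_2^2\le C\la^3$. So $\EE F\le1$, and Lemma \ref{transfer} gives
$(\Psi,F\Psi)\le C\sqrt M$. After multiplying $\Psi$ by a smooth cutoff
function of $\beta$ and normalizing, we may thus assume that
$F\le\la^\gamma\sqrt M$ on its support. This preserves \eqref{apri}.

Let $\beta_1$ and $\beta_2$ be the points of $\mathcal P$ and $2\mathcal P$
nearest to $\beta$, and let $V=\beta-\beta_2$. Almost everywhere,
$\nabla_\beta V$ is an orthogonal projection whose rank is at most the number
of $i$ with $|\lambda_i(\beta_2)|=2$. For these $i$ we have
$|\lambda_i(\beta_2-\beta_1)|\ge1$, while $\|\beta_2-\beta_1\|_2\le2F$. Hence,
in the Hilbert--Schmidt norm, $|\nabla_AV|\le\Lg^CF$. Also $\|V\|_2\le F$. We
cut off $V$ outside the support of $\Psi$ and apply Lemma \ref{virial}:
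\[
\Big|\EE\int j\cdot V\Big|\le\Lg^C\la^{-2\gamma}.
\]
Now write
\[
B=V+(1-\zeta)(B-V)+\sum_n\phi(x-n)v_n,\qquad v_n=(\Cv^{-1/2}(B-V))(n).
\]
For $n\in\Zz$ we have $|v_n|+|\nabla_\xi v_n|\le C\Lg$, and the second term is
$O(\kappa)$ at $n$. We reconstruct that term from its lattice values with a
fixed Schwartz kernel. In both sums the points $n\notin\Zz$ contribute
$O(\la^{-\infty})$ to $\EE\int j\cdot B$, since $j=0$ for $|x|>\la$ and the
coefficients have polynomially bounded expectations in $\Psi$. From
$\Pi^2=Q^2-g\sigma B$ we conclude that
\begin{equation}\label{red}
\|\Pi\Psi\|^2\le C\kappa+g\Big|\EE\sum_{n\in\Zz}v_n\cdot J_n\Big|,\qquad
J_n=\int\phi(x-n)^Tj(x)\,dx .
\end{equation}

\subsection{Sparse sets}
We call a random set $\Ss\subset\Zz$ \emph{sparse} if
$(\Psi,|\Ss|^{1/2}\Psi)\le\Lg^C\sqrt M$. The following criterion results from
Lemma \ref{transfer}, applied to $(\sum_n(F_n-1)_+^2)^{1/2}$.
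\begin{itemize}
\item[(S)] The set $\{n:F_n>2\}$ is sparse if
$\EE(F_n-1)_+^2=O(\la^{-\infty})$ and the shift $A\to A+U$, at fixed $Z$,
changes $(F_n)_{n\in\Zz}$ by at most $\Lg^C\|\curl U\|_2$ in Euclidean norm.
\end{itemize}

Let $f$ be a real band-limited vector field with
$\sup_x\sum_n|f(x-n)|\le\Lg^C$, and let $f_n=f(\cdot-n)$ and
$K_n=\int j\cdot f_n$. We claim that
\begin{equation}\label{sparse}
\EE\sum_{n\in\Ss}|K_n|\le\la^{-\gamma/3}\qquad\text{if $\Ss$ is sparse.}
\end{equation}
To see this, normalize $f$ so that $\sum_n|f_n|\le1$. Put
$\varrho=\|\Psi\|_x^2$, $\varrho_n=\int|f_n||\Psi|^2$ and
\[
V'=\sum_{n\in\Zz}c_nf_n,\qquad c_n=\frac{K_n}{\varrho_n+(1+\varrho)/M}.
\]
Since $|K_n|\le\varrho_n$, we have $|c_n|\le1$ and $\sum|c_n|\le M$. Thus
$\|V'\|_2^2\le\sum c_n^2\le M$. Both $|\nabla_AK_n|^2$ and
$|\nabla_A\varrho_n|^2$ are at most $4\varrho_n\int|f_n||\nabla_A\Psi|^2$. This
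gives
\[
|\nabla_AV'|^2\le\sum_n|\nabla_Ac_n|^2\le CM\|\nabla_A\Psi\|_x^2/(1+\varrho).
\]
Lemma \ref{virial} yields $\EE\sum c_nK_n\le C\la^{-3\gamma}$. By Schwarz'
inequality, the event $|\Ss|\le\la^\gamma M$ contributes at most
$C\la^{-\gamma}$ to $\EE\sum_{\Ss}|K_n|$. Its complement contributes at most
its probability in $\Psi$, which is at most $\Lg^C\la^{-\gamma/2}$. This
proves \eqref{sparse}.

Let $\operatorname{rms}_r(x)$ be the root mean square of $B_3$ over the ball
of radius $r$ around $x$. We apply (S) to
\[
F_n=\max\Big\{\Lg^{-1}\sup_{|x-n|\le3\Lg}(|B|+|\nabla B|),\
3-10\inf_{|x-n|\le1}\operatorname{rms}_{\Lg}(x)\Big\}.
\]
The first condition follows from Gaussian concentration, since
$\EE B_3(0)^2=1/(6\pi)>1/25$ and $\operatorname{rms}_r$ is
$Cr^{-3/2}$-Lipschitz in $B\in L^2$. The second follows from Sobolev's
inequality for band-limited fields.

Let $f_0$ be a fixed real band-limited Schwartz function with integral $1$.
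By \eqref{cur}, the mass of $\Psi$ in the unit cube at $n$ differs from
$|\int j(x)f_0(x-n)dx|$ by errors whose sum over $n$ is at most
$C\|\nabla_xj\|_1$. By \eqref{sparse}, the cubes with $F_n>2$ therefore carry
mass at most $C\|\Pi\Psi\|+o(1)$. All other cubes consist of
$(\Lg,10)$-regular points in the sense of Lemma \ref{regular}. Hence
$1\le o(1)+C\Lg^3(1+\|\Pi\Psi\|)\|\Pi\Psi\|$, so that
\begin{equation}\label{kin}
\|\Pi\Psi\|^2\ge c\Lg^{-6}.
\end{equation}

\subsection{Reduction to a local estimate}
Let $\mathcal K$ be the cube of $\ell^3$ lattice points centred at $0$. Put
$s=(\xi_n)_{n\in\mathcal K}$ and
\[
A_s=A^{\rm out}+A^{\rm in}_s,\qquad
A_s^{\rm in}=\sum_{n\in\mathcal K}\phi(x-n)\xi_n,\qquad Q_s=\sigma(p+gA_s),
\]
with $A^{\rm out}$ fixed. A bar, or $\EE_s$, denotes the average over $s$.
Let $\Phi_s$ be smooth spinors with a common compact support, depending
smoothly on $s$ with polynomial bounds. For $\nu>0$ define $Y_s=Q_s\Phi_s$ and
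\begin{align*}
m(s)&=\int_{|x|\le\ell}|\Phi_s|^2+\la^{-10}\|\Phi_s\|_x^2,\\
\Rr(s)&=\nu^{-1}\|Y_s-\bar Y\|_x^2+\nu\|\Phi_s-\bar\Phi\|_x^2
+\nu\|\nabla_s\Phi_s\|_x^2\\
&\qquad+\la^{1/4}\int_{|x|\le\ell}|Y_s|^2+\la^{-1/4}m(s).
\end{align*}

\begin{lem}\label{local}
Suppose that $|B^{\rm out}|+|\nabla B^{\rm out}|\le2\kappa$ for
$|x|\le\ell/4$, and that $v(s)\in\R^3$ is Lipschitz with
$|v|+|\nabla_sv|\le C\Lg$. Let $J_0$ be as in \eqref{red}, with the current
of $\Phi_s$. Then for every $N$, and $\la\ge\la_0(N,\al)$,
\[
|\EE_s\,v\cdot J_0|\le\Lg^{-N}\bar m+\la^{1/N}\bar\Rr .
\]
\end{lem}

We first complete the proof of the theorem. Translate the construction to
each $n\in\Zz$, and let $\Ss$ be the set of $n$ for which the hypothesis on
$B^{\rm out}$ fails. The event $n\in\Ss$ does not depend on the variables in
the cube at $n$. The set $\Ss$ is sparse by (S), with
$F_n=\kappa^{-1}\sup_{|x-n|\le\ell/4}(|B^{\rm out}|+|\nabla B^{\rm out}|)$.
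Indeed, these fields have variance $O(\mu)=O(\kappa^2\Lg^{-2})$ there, and a
shift by $U$ changes $\xi$ by at most $\mu^{-1/2}\|\curl U\|_2$.

Fix one of the $\ell^3$ residue classes of $\Zz$ modulo $\ell$. Its cubes are
disjoint. Let $\EE_n$ be the average over the variables in the cube at $n$.
With sums running over the class, put
\[
\Nn=\sum_n(1-\EE_n),\qquad\Phi=(1+\nu\Nn)^{-1}\Psi,\qquad\nu=\la^{-2\gamma}/M .
\]
The operator $\Nn$ commutes with $\nabla_\xi^*\nabla_\xi$ and is dominated by
it. Since $\|\nabla_\xi\Psi\|^2\le CM/\mu$,
\[
\|\Psi-\Phi\|^2+\nu\|\Nn^{1/2}\Phi\|^2+\nu\|\nabla_\xi\Phi\|^2
\le\Lg^C\la^{-2\gamma}.
\]
Moreover $[\Nn,Q]=X-X^*$ with $X=g\sum_n\sigma A^{{\rm in},n}(x)\EE_n$. This
operator raises $\Nn$ by one, and
$\|X\|\le C\sup_x\sum_{n\in\Z^3}|\phi(x-n)|\le\Lg^C$. From
$(1+\nu\Nn)Q\Phi=Q\Psi+\nu[\Nn,Q]\Phi$ we get $\|Q\Phi\|\le\la^{-1/3}$ and
\[
\nu^{-1}\|\Nn^{1/2}Q\Phi\|^2\le2\nu^{-2}\|Q\Psi\|^2+\Lg^C\nu M
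\le\Lg^C\la^{-2\gamma}.
\]
Summed over the class, the expectations of $\Rr$ are thus at most
$\Lg^C\la^{-2\gamma}$, and those of $m$ are at most $C$.

In \eqref{red} we estimate the terms $n\in\Ss$ by \eqref{sparse}. In the
others we replace $\Psi$ by $\Phi$, at a total cost $\Lg^C\la^{-\gamma}$, and
apply Lemma \ref{local} with $N\ge1/\gamma$. Since $\ell^3\Lg^{-N}\le\kappa$,
summing over the classes gives $\|\Pi\Psi\|^2\le C\Lg^{-7}$. This contradicts
\eqref{kin}.

\subsection{Proof of Lemma \ref{local}}
Define $\varphi(s)=\langle\Phi_s,Y_s\rangle-2\Re\langle\Phi_s,\bar Y\rangle$.
Since $Q_s$ is symmetric,
\begin{align}
\nabla_s\varphi&=g\int j\cdot\nabla_sA_s
+2\Re\langle\nabla_s\Phi_s,Y_s-\bar Y\rangle,\label{da}\\
\varphi(s')-\varphi(s)&=\Re\langle\Phi_s,(Q_{s'}-Q_s)\Phi_{s'}\rangle
+\Re\langle\Phi_{s'}-\Phi_s,Y_s+Y_{s'}-2\bar Y\rangle.\label{db}
\end{align}
We shall move $A$ in the direction $-B$, first in a ball and then in one
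shell after another. By \eqref{da}, $\varphi$ increases by a volume term. By
\eqref{db}, its increment is only a surface term.

\smallskip
\emph{Step 1: The deformation.} Put
\[
r=\lfloor\Lg^{1/400}\rfloor,\qquad d=r^{16},\qquad R=r^{64},\qquad I=R/d .
\]
Let $\omega$ be a probability density with spectrum in $|k|\le\frac12$ which
is comparable to $e^{-\sqrt{|x|}}$ and whose derivatives are $O(\omega)$. (One
convolves $e^{-\langle x\rangle^{1/2}}$ with the square of a real function
that has spectrum in $|k|\le\frac14$ and is $O(e^{-|x|^{2/3}})$.)

Fix $y\in\Z^3$ with $|y|\le\ell/20$, and let $R_i=R+(i-1)d$. Let $w_0$ and
$w_1,\dots,w_I$ be the convolutions of $d^{-3}\omega(x/d)$ with the indicator
functions of the ball $|x-y|<R$ and of the shells $R_i\le|x-y|<R_{i+1}$. Then
$\sum w_i\le1$, and all $w_i$ are $O(\la^{-\infty})$ for $|x|\ge\ell/10$. For a
combination $u$ of the $w_i$ with coefficients in $[0,1]$, set
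\[
\tilde A=\zeta_{1/d}A_s^{\rm in},\qquad a_u=-\curl(u\tilde A),\qquad
\Mm_us=\big((\zeta\Cv^{-1/2}a_u)(n)\big)_{n\in\mathcal K}.
\]
Since $\zeta=1$ on the spectrum of $a_u$, the sampling theorem gives
\begin{equation}\label{samp}
A_{s+\Mm_us}=A_s+a_u+O(\la^{-\infty}|s|)\qquad\text{in }C^2(\R^3).
\end{equation}
Using $|\nabla u|\le Cu/d$ and $\|\zeta_{1/d}\Cv^{1/2}\|\le C\sqrt d$, we find
$\|\Mm_u\|\le C\|u\|_\infty$ and $\|\Mm_u\|_{HS}\le C\|u\|_2$.

For a constant $b\ge10$ let $\G_b$ be the set of $s$ with $|s|\le b\ell^2$ and
the following properties.
\begin{itemize}
\item[(i)] For $|x|\le\ell/4$, the fields $A_s^{\rm in}$, $\tilde A$ and their
derivatives up to order $3$ are bounded by $br$, and
$|\curl(A_s^{\rm in}-\tilde A)|\le brd^{-1/2}$. Moreover,
$\operatorname{rms}_r(x)\ge1/b$ for the field $B_s^{\rm in}$.
\item[(ii)] For all $y$ and all $w=w_i$, the numbers $|\Mm_ws|$, $|\Mm_w^Ts|$
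and $|s\cdot\Mm_ws-\tr\Mm_w|$ are at most $brR^{3/2}$.
\end{itemize}
The upper thresholds in (i) and (ii) are at least $cr$ times the $L^2$ norms
of the corresponding linear and quadratic Gaussian expressions. Gaussian
concentration and a union bound over $\Lg^C$ events give
\begin{equation}\label{rare}
\mathbb P(s\notin\G_{10})\le\Lg^Ce^{-cr}=O(\Lg^{-\infty}).
\end{equation}
For the same reason, the $1$-neighbourhood of $\G_b$ lies in $\G_{4b}$ when
$\la$ is large. Constants may now depend on $b$.

Let $\tau_0=r^{-2}R^{-3/2}$ and $\tau_i=\tau=1/(rd)$ for $i\ge1$. Define $u(t)$
for $0\le t\le I+1$ by $u(0)=0$ and $\dot u=\tau_iw_i$ on $(i,i+1)$. Put
$s(t)=s+\Mm s$ with $\Mm=\Mm_{u(t)}$. Since $u\le\tau$, this is an invertible
change of variables. For $H\ge0$ we have
$\EE_sH(s)=\EE_s[H(s(t))\Delta_t(s)]$, where
\[
\ln\Delta_t=\ln\det(1+\Mm)-s\cdot\Mm s-\tfrac12|\Mm s|^2 .
\]
As $\ln\det(1+\Mm)=\tr\Mm+O(\|\Mm\|_{HS}^2)$, condition (ii) shows that on
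$\G_b$
\begin{equation}\label{jac}
|\ln\Delta_t|\le1\quad(t\le1),\qquad|\ln\Delta_t|\le R^6=o(\Lg)\quad(t\le I+1).
\end{equation}
If $t\le1$ and $s(t)\in\G_b$, then $|s-s(t)|\le2|\Mm s(t)|\le1$, and so
$s\in\G_{4b}$.

\smallskip
\emph{Step 2: The volume term.} Let $s\in\G_b$ and $t\in(i,i+1)$, and put
$h(t)=\int w_i|\Phi_{s(t)}|^2$. On $|x|\le\ell/4$, the field $a_{u(t)}$ and its
first two derivatives are bounded by $Cru\le C/d$. Hence all $|x|\le\ell/5$
are $(r,Cb)$-regular for $B_{s(t)}$, and in this region
\[
|a_{w_i}+w_iB_{s(t)}|\le Cr^{-7}w_i .
\]
Let $\psi=\chi w_i^{1/2}\Phi_{s(t)}$, where $\chi$ cuts off smoothly between
$|x|=\ell/10$ and $|x|=\ell/5$. With $\Pi$ and $Q$ taken at $s(t)$, the
identity $-g\sigma B=\Pi^2-Q^2$ gives
\[
g\int j\cdot a_{w_i}\ge\|\Pi\psi\|_x^2-\|Q\psi\|_x^2-Cr^{-7}h-\Rr(s(t)).
\]
Here $\|\Pi\psi\|_x^2\ge cr^{-6}\|\psi\|_x^2$ by Lemma \ref{regular}, while
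$\|Q\psi\|_x^2\le Cd^{-2}h+\Rr(s(t))$. By \eqref{da} and \eqref{samp},
\begin{equation}\label{vol}
\frac d{dt}\varphi(s(t))\ge c\tau_ir^{-6}h(t)-\Lg^C\Rr(s(t)).
\end{equation}

\smallskip
\emph{Step 3: The surface term.} Let $i\ge1$ and $s'=s(t)$. Let $\theta$ be
equal to $1$ inside the $i$-th shell and $0$ outside it, with
$|\nabla\theta|\le1/d$. Then
\[
\langle\theta\Phi_s,(Q_{s'}-Q_s)\Phi_{s'}\rangle
=\langle\theta\Phi_s,Y_{s'}\rangle
-\langle\theta Y_s-i(\sigma\nabla\theta)\Phi_s,\Phi_{s'}\rangle .
\]
Put $U_i=w_0+\dots+w_i$. Both $|\nabla\theta|$ and $(1-\theta)|a_{u(t)}|$
vanish for $|x-y|<R_i$, and they are at most $CU_i/d+O(\la^{-\infty})$
elsewhere. At a point of the latter region with distance $\rho d$ from the
shell, $w_i\ge ce^{-\sqrt\rho}$ and $U_i\le Ce^{-3\sqrt\rho/4}$. So \eqref{db}
and Schwarz' inequality give
\begin{equation}\label{surf}
|\varphi(s(t))-\varphi(s)|\le Cd^{-1}\sqrt{h(t)m_i}+C\Rr(s)+C\Rr(s(t)),
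\end{equation}
where $m_i=\int_{|x-y|\ge R_i}e^{-\sqrt\rho/2}|\Phi_s|^2$. Observe that
\[
\sum_{i=1}^Im_i\le C\int_{|x-y|\le3R}|\Phi_s|^2+O(\Lg^{-\infty})m(s).
\]

\smallskip
\emph{Step 4: Typical fields carry almost no mass.} Let $q=1$ on $[0,1]$ and
$q(t)=(1-(t-1)/I)^2$ on $[1,I+1]$. Integration by parts gives
\[
\int_0^{I+1}q\,\frac d{dt}\varphi(s(t))\,dt
=\frac2I\int_1^{I+1}\sqrt q\,[\varphi(s(t))-\varphi(s)]\,dt .
\]
We insert \eqref{vol} on the left and \eqref{surf} on the right, and use
\[
\frac{C\sqrt{qhm_i}}{Id}\le c\tau r^{-6}qh+\frac{C'r^6m_i}{\tau R^2}.
\]
Since $r^{12}/(\tau_0\tau R^2)=1/r$, the result is
\[
\int_0^1h(t)\,dt\le\frac Cr\sum_im_i
+\Lg^C\int_0^{I+1}[\Rr(s)+\Rr(s(t))]\,dt .
\]
We average this over $s\in\G_{4b}$ and change variables by \eqref{jac}. For
$X_b(y)=\EE_s[1_{\G_b}\int_{|x-y|\le R}|\Phi_s|^2]$ we obtain
\[
X_b(y)\le\frac{C_b}r\max_{|y'-y|\le4R}X_{4b}(y')
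+O(\Lg^{-\infty})\bar m+\la^{o(1)}\bar\Rr .
\]
Starting from $|y|\le\ell/30$, this can be iterated any fixed number of
times, and $X_b\le\bar m$. Hence, for every $N$ and large $\la$,
\begin{equation}\label{mass}
\EE_s\Big[1_{\G_{40}}\int_{|x|\le\ell/40}|\Phi_s|^2\Big]
\le\Lg^{-N}\bar m+\la^{1/N}\bar\Rr .
\end{equation}

\smallskip
\emph{Step 5: The remaining fields.} Let
$\vartheta=\min\{1,\dist(s,\G_{10})\}$. Since $1-\vartheta$ is supported in
$\G_{40}$, the term $\EE_s(1-\vartheta)v\cdot J_0$ is controlled by
\eqref{mass} and the decay of $\phi$. For the other part we use \eqref{da} and
integrate by parts in $\xi_0$:
\[
g\,\EE_s\,\vartheta v\cdot J_0=\EE_s[\Theta(\varphi-\bar\varphi)]+O(\Lg\bar\Rr),
\qquad\Theta=\xi_0\cdot\vartheta v-\operatorname{div}_{\xi_0}(\vartheta v).
\]
Here $|\Theta|\le C\Lg(1+|\xi_0|)$, and $\Theta=0$ almost everywhere on
$\G_{10}$. Averaging \eqref{db} over one of its arguments gives
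\[
|\varphi(s)-\bar\varphi|\le\Lg^C(1+|s|)\sqrt{m(s)\bar m}
+\|\Phi_s-\bar\Phi\|_x\|Y_s-\bar Y\|_x+\bar\Rr .
\]
By \eqref{rare} and Schwarz' inequality, the first term contributes
$O(\Lg^{-\infty})\bar m$. The others contribute $O(\Lg\bar\Rr)$, because
$\EE_s|\xi_0|^2|H|^2\le C\EE_s(|H|^2+|\nabla_sH|^2)$ for any $H$, in
particular for $H=\Phi_s-\bar\Phi$. Since $N$ in \eqref{mass} is arbitrary,
the lemma follows.\qed

\appendix
\section{Auxiliary Lemmas}

Consider vertices $1,\dots,2n$, joined consecutively by $2n-1$ electron lines,
and a pairing $\pi$ of the vertices by photon lines. A photon line with
momentum $k$ gives a factor $\sigma G(k)$ at both ends. An electron line gives
$S(q+\sum k)$, with $S$ as in Section 3.1 and the sum taken over the photon
lines passing over it. Let $\Gamma_\pi(q)$ be the integral of the ordered
product. We call $\pi$ \emph{irreducible} if some photon line passes over each
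electron line. We write $\Gamma'_\pi$ if on one \emph{marked} line $S$ is
replaced by a matrix function bounded by $|q|^{-1}(|q|+\ep)^{-1}$.

\begin{lem}\label{graphs}
For irreducible $\pi$, $\eta>0$ and $0<\ep\le1$,
\[
|\Gamma_\pi(q)|\le C_{n,\eta}\,\ep^{-\eta}|q|,\qquad
|\Gamma'_\pi(q)|\le C_{n,\eta}\,\ep^{-\eta}.
\]
\end{lem}

\begin{proof}
The function $\Gamma_\pi$ is odd, since it contains an odd number of factors
$S$ and the polarization sums are even. Also
$|\nabla S|\le C|q|^{-1}(|q|+\ep)^{-1}$. So the second bound implies the first.
We prove the second by induction on $n$.

Call an interval of vertices closed if $\pi$ maps it to itself. By
irreducibility, proper closed intervals avoid $1$ and $2n$. The maximal ones
are therefore disjoint and not adjacent. Integrating them out replaces
electron lines by products $S\Gamma_{\pi_1}S\cdots\Gamma_{\pi_i}S$ with smaller
irreducible pairings. By induction, such a product is bounded by
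$C\ep^{-\eta}(|q|+\ep)^{-1}$, or by $C\ep^{-\eta}|q|^{-1}(|q|+\ep)^{-1}$ if it
contains the mark. Since $\eta$ is arbitrary, it suffices to integrate these
majorants for a pairing without proper closed intervals.

Attach an external leg to each end of the chain. Then at least three lines
leave any proper nonempty set of vertices. Double every internal line except
the marked one; this gives $3(2n-1)$ edges. For any partition of the vertices
into $i\ge2$ blocks, at least $(3i-2)/2$ lines join different blocks, and
hence at least $3(i-1)$ edges do. By the theorem of Tutte and Nash-Williams
\cite{T,NW}, this condition is equivalent to the existence of three
edge-disjoint spanning trees. These trees use all edges. So each unmarked line
is omitted by exactly one of them, and the marked line by exactly two.

For small $\eta$, give each of the three trees the weight $(1-\eta)/3$, and
give the electron chain, a fourth spanning tree, the weight $\eta$. The
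momenta of the lines omitted by a spanning tree can serve as integration
variables, with Jacobian one. H\"older's inequality therefore bounds the
integral by $\prod_e\|f_e\|_{p_e}$, where $f_e$ is the majorant on the line $e$
and $1/p_e$ is the total weight of the trees omitting $e$. For photon lines
$p_e=3/(1+2\eta)$, and $|k|^{-1}1_{|k|\le1}$ has finite norm. For unmarked
electron lines $p_e=3/(1-\eta)$ and the norm is $C\ep^{-\eta}$. For the marked
line $p_e=3/(2-2\eta)$ and the norm is $C\ep^{-2\eta}$.
\end{proof}

\begin{lem}\label{twod}
There are $\beta,b>0$ such that the operator
\[
\Dd=\Dd_\perp+\beta(|X|^2-b)\sigma_3,\qquad
\Dd_\perp=\sigma_1(p_1-X_2)+\sigma_2(p_2+X_1),
\]
on $L^2(\R^2;\C^2)$ has zero as an isolated simple eigenvalue. Its normalized
eigenfunction $u_0$ satisfies $\langle u_0,\sigma_3u_0\rangle\ne0$ and lies in
all polynomially weighted $L^2$ spaces. The reduced resolvent is bounded on
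these spaces.
\end{lem}

\begin{proof}
The kernel of $\Dd_\perp$ is the lowest Landau level with spin down, and
$\Dd_\perp^2\ge4$ on its complement. The compression of $|X|^2$ to the kernel
has the simple eigenvalues $1,2,\dots$. The first belongs to the Gaussian
$\psi_0$. Put $m=\beta(|X|^2-b)$. We have $\{\Dd,\sigma_3\}=2m$, and
$\{\Dd_\perp,m\sigma_3\}$ is off-diagonal, of size $2\beta|X|$. Since
$\|u_\uparrow\|\le\frac12\|\Dd_\perp u\|$, this gives
\[
\langle u,mu\rangle\le\|u\|\|\Dd u\|,\qquad
\tfrac12\|\Dd_\perp u\|^2+\|mu\|^2\le\|\Dd u\|^2+C\beta^2\|Xu\|^2 .
\]
In particular, $\Dd$ has compact resolvent.

Let $|b-1|\le1/20$, $\|u\|=1$ and $\|\Dd u\|\le\beta/10$. Then
$\|Xu\|^2\le3/2$, $\|\Dd_\perp u\|\le C\beta$ and $\||X|^2u\|\le C$. Such
vectors form a precompact set. Their limit points as $\beta\to0$ lie in the
kernel of $\Dd_\perp$ and satisfy $\|Xu\|^2<2$, so they are not orthogonal to
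$\psi_0$. For small $\beta$, the spectral subspace $|\Dd|\le\beta/10$ thus has
dimension at most one.

Solve $\Dd_\perp\psi_1=(|X|^2-1)\psi_0$ by a polynomial times a Gaussian. The
vector $\psi_0+\beta\psi_1$ shows that $\Dd$ has an eigenvalue
$\beta(b-1)+O(\beta^2)$. By continuity it vanishes for some $b$, and then
$\langle u_0,\sigma_3u_0\rangle=-1+O(\beta^2)$. The weighted bounds follow by
induction from $[\Dd,\langle X\rangle^i]=O(\langle X\rangle^{i-1})$.
\end{proof}

\begin{lem}\label{virial}
Let $\Psi$ be a normalized smooth state. Let $V$ be a bounded, locally
Lipschitz function of finitely many field variables, with polynomially bounded
gradient and values in a finite-dimensional space of real band-limited $L^2$
vector fields. With $|\nabla_AV|$ the Hilbert--Schmidt norm,
\[
g\Big|\EE\int j\cdot V\Big|\le C\|Q\Psi\|
\Big((1+\|\nabla_A\Psi\|)\sup\|V\|_2+\big\||\nabla_AV|\Psi\big\|\Big).
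\]
\end{lem}

\begin{proof}
The longitudinal part of $V$ is $\nabla h$, where $\|h\|_\infty\le C\|V\|_2$
because $|k|^{-1}$ is locally square integrable. Since
$\sigma\nabla h=i[Q,h]$, it obeys the bound. We may thus assume $V\in\hh$ and,
by mollification, that $V$ is smooth. Write $V=\sum V_ie_i$ with orthonormal
$e_i$. Let $\partial_i$ be the derivative along $e_i$, and let
$\Theta=\sum\partial_i^*V_i$. Differentiating $\langle\Psi,Q\Psi\rangle$ gives
\[
g\,\EE\int j\cdot V=(\Theta\Psi,Q\Psi)-2\Re(V\cdot\nabla_A\Psi,Q\Psi).
\]
Put $\varrho=\|\Psi\|_x^2$. Since
$[\partial_i,\partial_l^*]=(e_i,\Cv^{-1}e_l)$, two integrations by parts yield
\[
\EE\varrho\Theta^2=\EE\Big[\Theta\,V\cdot\nabla_A\varrho+\varrho(V,\Cv^{-1}V)
+\sum_{i,l}\partial_i(\varrho V_l)\,\partial_lV_i\Big].
\]
As $\Cv^{-1}\le1$ and $|\nabla_A\varrho|\le2\|\Psi\|_x\|\nabla_A\Psi\|_x$,
Schwarz' inequality bounds $\|\Theta\Psi\|$ by a constant times the bracket in
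the lemma.
\end{proof}

\begin{lem}\label{transfer}
Let $\Psi$ be a normalized smooth state and let $Z$ be independent of $A$. If
$F\ge0$ and $|F(A+U,Z)-F(A,Z)|\le K\|\curl U\|_2$ for all $U$ in the
Cameron--Martin space, then
\[
(\Psi,F\Psi)\le\EE F+4\pi K\|\nabla_A\Psi\| .
\]
\end{lem}

\begin{proof}
Fix $Z$ and put $\varrho=\|\Psi\|_x^2$. Let $A_t=tA+\sqrt{1-t^2}\,\hat A$,
with an independent copy $\hat A$. The Gaussian covariance formula reads
\[
\EE\varrho F-\EE F=\int_0^1\EE\,(\partial_UF)(A_t)\,dt,\qquad
U=\Cv\nabla_A\varrho(A).
\]
Now $\|\curl U\|_2\le2\pi|\nabla_A\varrho|$ and
$\EE|\nabla_A\varrho|\le2\|\nabla_A\Psi\|$.
\end{proof}

For a smooth classical field and $r,b\ge1$, we call $x$ \emph{$(r,b)$-regular}
if $\operatorname{rms}_r(x)\ge1/b$ and $|B|+|\nabla B|\le br$ within distance
$2r$ of $x$.

\begin{lem}\label{regular}
If $\Omega$ is the set of $(r,b)$-regular points, then
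\[
\int_\Omega|\psi|^2\le C_{b,g}\,r^3(\|\psi\|_x+\|\Pi\psi\|_x)\|\Pi\psi\|_x .
\]
\end{lem}

\begin{proof}
Let $0\le\chi\le1$ be $1$-Lipschitz, equal to $1$ within distance $r$ of
$\Omega$ and $0$ beyond distance $2r$. Since $gB_3=i[\Pi_1,\Pi_2]$,
\[
g\int\chi B_3^2|\psi|^2\le2\|\Pi(\chi B_3\psi)\|_x\|\Pi\psi\|_x
\le Cbr(\|\psi\|_x+\|\Pi\psi\|_x)\|\Pi\psi\|_x .
\]
Replace $|\psi|^2$ by its average over balls of radius $r$. This changes the
integral by at most
$b^2r^3\|\nabla|\psi|^2\|_1\le2b^2r^3\|\psi\|_x\|\Pi\psi\|_x$. The new integral
is at least $b^{-2}\int_\Omega|\psi|^2$.
\end{proof}

\end{document}
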